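\documentclass[twoside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\sg}{{\mathsf g}}
\newcommand{\sw}{{\mathsf w}}
\newcommand{\dt}{\partial_t}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title[Rough current-vortex sheets]{Well-posedness of 3D incompressible current-vortex sheets\\ below the Lipschitz threshold}
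\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study current-vortex sheets in ideal incompressible magnetohydrodynamics under the strict Syrovatskii condition. Solutions are known to exist when the velocity and the magnetic field belong to $H^3$. For every real $s>7/3$ we prove existence, uniqueness, continuous dependence and an estimate without loss of derivatives, for fields in $H^s$ and a front in $H^{s+1/2}$, provided that the initial vorticity and current are H\"older continuous on each side of the front. This proviso is automatic if $s>5/2$. If $s\le5/2$, the initial fields need not be Lipschitz and the front may have unbounded curvature. No flatness is assumed. We also obtain a continuation criterion of Beale--Kato--Majda type.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Eulerian description}

The velocity $u$, the magnetic field $H$ and the total pressure $q$ of an ideal incompressible plasma of unit density obey
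\begin{equation}\label{mhd}
\begin{cases}
\dt u+(u\cdot\nabla)u-(H\cdot\nabla)H+\nabla q=0,\\
\dt H+(u\cdot\nabla)H-(H\cdot\nabla)u=0,\\
\dv u=\dv H=0.
\end{cases}
\end{equation}
A current-vortex sheet consists of a front $\Gamma(t)=\{x_3=f(t,x')\}$, $x'=(x_1,x_2)$, and of two solutions $(u^\pm,H^\pm,q^\pm)$ of \eqref{mhd} in the regions $\Omega^\pm(t)=\{x_3\gtrless f(t,x')\}$, coupled by
\begin{equation}\label{jump}
\dt f=u^\pm\cdot N,\qquad H^\pm\cdot N=0,\qquad [q]=0\qquad\text{on }\Gamma(t).
\end{equation}
Here $N=(-\nabla'f,1)$, $\nabla'=(\partial_1,\partial_2)$ and $[q]=q^+-q^-$. A prime on a vector denotes its first two components, and repeated indices are summed.

Coulombel, Morando, Secchi and Trebeschi \cite{CMST} proved an a priori estimate for this problem with $u,H\in H^3$ and $f\in H^{7/2}$. Sun, Wang and Zhang \cite{SWZ} then constructed solutions in these spaces. Our purpose is to lower the regularity by almost two thirds of a derivative. This goes past the exponent $5/2$ at which $H^s$ ceases to embed in $W^{1,\infty}$.

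\subsection{The reference domain}

As in \cite{CMST,SWZ}, the plasma fills $\Omega=\T^2\times(-1,1)$, and
\begin{equation}\label{wall}
u_3=H_3=0\qquad\text{on }\Gamma_\pm:=\T^2\times\{\pm1\}.
\end{equation}
We put $\Omega^\pm=\Omega\cap\{x_3\gtrless0\}$ and $\Gamma=\T^2\times\{0\}$. The norm of a function defined on both sides of a front means the sum of its norms on the two sides. The Zygmund space of order $r$ is written $C^r_*$. It is the H\"older space $C^r$ when $r>0$ is not an integer.

For $s>2$, an \emph{$H^s$ state} is a triple $(f,u,H)$ such that $f\in H^{s+1/2}(\T^2)$, $|f|<1$, the fields $u,H$ are divergence free and of class $H^s$ on each side of the graph of $f$, condition \eqref{wall} holds, and $[u]\cdot N=H^\pm\cdot N=0$. We write
\[
\|(f,u,H)\|_s:=\|f\|_{H^{s+1/2}}+\|u,H\|_{H^s},\qquad \theta:=u^\pm\cdot N,\qquad \partial f:=(\theta,\nabla'f).
\]
The function $\theta$ has mean zero on $\T^2$. Along a solution it equals $\dt f$.

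\subsection{A formulation in the fixed domain}

We flatten the front with a smoothing map, following Lannes \cite{Lannes} and \cite{CMST}. We require in addition that the vertical coordinate lines cross the front orthogonally.

\begin{lemma}\label{lift}
Let $\delta,\gamma\in(0,1)$ and $K\ge1$. There is a linear map $f\mapsto\psi[f]$, from functions on $\T^2$ to vector fields on $\Omega$ vanishing near $\Gamma_\pm$, such that $\psi[f]=fe_3$ on $\Gamma$ and:
\begin{enumerate}
\item[(i)] it is continuous from $H^{r-1/2}(\T^2)$ to $H^r(\Omega)$ for $r\ge0$, from $W^{k,\infty}$ to $W^{k,\infty}$ for integers $k\ge0$, and from $C^r_*$ to $C^r_*$ for $r>0$;
\item[(ii)] if $|f|\le1-\delta$ and $\|f\|_{C^{1+\gamma}}\le K$, then $\Psi:=\mathrm{id}+\psi[f]$ is a $C^1$ diffeomorphism of $\overline\Omega$, $\det D\Psi\ge\delta^2/2$, and $\partial_3\Psi=N$ on $\Gamma$.
\end{enumerate}
\end{lemma}

The proof is given in Section \ref{seclift}. Set
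\[
A=(D\Psi)^{-1},\qquad J=\det D\Psi,\qquad M=JAA^T,\qquad (v,B,Q)=(u,H,q)\circ\Psi .
\]
On $\Gamma$ the vector $\partial_3\Psi$ is orthogonal to $\partial_1\Psi,\partial_2\Psi$, and $J=|N|^2$. Hence
\begin{equation}\label{Mnormal}
Me_3=e_3\quad\text{on }\Gamma,\qquad M=I\quad\text{near }\Gamma_\pm .
\end{equation}
For an $H^s$ state, $\Psi$ is of class $H^{s+1}$ with $s+1>5/2$. Composition with $\Psi^{\pm1}$ is therefore bounded on $H^s$ and strongly continuous with respect to $f$; see \cite{IKT}. Thus bounds on $\|(f,u,H)\|_s$ are equivalent to bounds on $(f,v,B)$ in
\[
\mathbf H^s:=H^{s+1/2}(\T^2)\times H^s(\Omega^\pm)\times H^s(\Omega^\pm).
\]
Convergence of states will mean convergence in $\mathbf H^s$. It does not depend on the choice of $\psi$.

We use the Els\"asser variables $V=v+B$ and $Z=v-B$, together with
\[
W=A(Z-\psi[\theta]),\qquad \alpha=(D\Psi)^TV,\qquad \omega=\curl\alpha=JA\,\big(\curl(u+H)\big)\circ\Psi .
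\]
The problem is invariant under $H\mapsto-H$. So every identity below has a twin in which $V$ and $Z$ are exchanged. \emph{Inside a norm, $W$, $\alpha$ and $\omega$ stand for both twins.} By Piola's identity, the constraints on a state read
\begin{equation}\label{constr}
\dv(M\alpha)=0\ \text{ in }\Omega^\pm,\qquad (M\alpha^\pm)_3=\theta\ \text{ on }\Gamma,\qquad (M\alpha)_3=0\ \text{ on }\Gamma_\pm .
\end{equation}
Moreover $W=(Z',0)$ on $\Gamma\cup\Gamma_\pm$. The evolution equations become
\begin{equation}\label{eqV}
\dt V+(W\cdot\nabla)V+A^T\nabla Q=0\qquad\text{in }\Omega^\pm .
\end{equation}
Since $\alpha=V_i\nabla\Psi_i$ and $(\dt+W\cdot\nabla)\Psi=Z$, they imply
\begin{align}
\dt\alpha+\omega\times W+\nabla(W\cdot\alpha+Q)&=V_i\nabla Z_i,\label{eqalpha}\\
\dt\omega+(W\cdot\nabla)\omega&=(\omega\cdot\nabla)W-\omega\dv W+\nabla V_i\times\nabla Z_i .\label{eqomega}
\end{align}

\subsection{The main results}

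\subsubsection{The stability condition and earlier work}

The strict form of the stability condition of Syrovatskii \cite{Syr} is
\begin{equation}\label{syro}
|H^+\times[u]|^2+|H^-\times[u]|^2<2\,|H^+\times H^-|^2 .
\end{equation}
It holds exactly when the $2\times2$ matrix
\[
\sg:=\tfrac12\,(H^+)'\otimes(H^+)'+\tfrac12\,(H^-)'\otimes(H^-)'-\tfrac14\,[u']\otimes[u']
\]
is positive definite. Indeed, the right side of \eqref{syro} minus the left side equals $8|N|^2\det\sg$, and $\sg$ has at most one negative eigenvalue.

The $H^3$ estimate of \cite{CMST} requires a nearly flat front and the stronger condition $\max_\pm|H^\pm\times[u]|<|H^+\times H^-|$, due to Trakhinin \cite{Tra}. Both restrictions were removed in \cite{SWZ}, where existence and uniqueness are proved in $H^k$ for integers $k\ge3$. Liu and Xin \cite{LX} allow unequal densities and fronts that are not graphs. They obtain well-posedness, including continuous dependence, in $H^{3k/2}$ for integers $k\ge3$. Global solutions near equilibria in two dimensions were found by Cai and Lei \cite{CL}. We know of no earlier result for \eqref{mhd}--\eqref{wall} below $H^3$.

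Low regularity theories exist for one-phase problems under the Taylor sign condition. For MHD, Ifrim, Pineau, Tataru and Taylor \cite{IPTT} and Hao and Yang \cite{HY} come down to $s>5/2$. Irrotational water waves were solved for non-Lipschitz velocities by Alazard, Burq and Zuily \cite{ABZ}, by means of Strichartz estimates. The use of such estimates for water waves with vorticity is suggested in \cite[Remark 1.2]{WZZZ}.

\subsubsection{Statement of the results}

Throughout the paper,
\begin{equation}\label{sgamma}
s>\tfrac73,\qquad 0<\gamma<\min\big(s-\tfrac73,\tfrac12\big).
\end{equation}
An \emph{$(s,\gamma)$-solution} on $[0,T]$ is a solution of \eqref{mhd}--\eqref{wall}, with pressure $q\in L^\infty(0,T;H^1(\Omega))$ of mean zero, such that $\sup|f|<1$ and
\[
\sup_{[0,T]}\big(\|(f,u,H)\|_s+\|\curl u,\curl H\|_{C^\gamma}\big)+\|\partial f\|_{L^4(0,T;C^{1+\gamma})}<\infty .
\]

\begin{theorem}\label{main}
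Assume \eqref{sgamma}, and let $\delta\in(0,1/2)$ and $R>0$. There are $T_0,C_1>0$, depending only on $s,\gamma,\delta,R$, with the following properties. Let $(f_0,u_0,H_0)$ be an $H^s$ state such that
\begin{equation}\label{data}
|f_0|\le1-2\delta,\qquad \sg_0\ge2\delta I,\qquad \|(f_0,u_0,H_0)\|_s+\|\curl u_0,\curl H_0\|_{C^\gamma}\le R .
\end{equation}
\begin{enumerate}
\item[(i)] There is an $(s,\gamma)$-solution on $[0,T_0]$ with these data, and $(f,v,B)\in C([0,T_0];\mathbf H^s)$. It satisfies $|f|\le1-\delta$, $\sg\ge\delta I$ and
\begin{equation}\label{final}
\begin{aligned}
\sup_{[0,T_0]}\big(\|(f,u,H)\|_s+\|q\|_{H^s}+\|\curl u,\curl H\|_{C^\gamma}\big)&\le C_1,\\
\|u,H,q,\partial f\|_{L^4(0,T_0;C^{1+\gamma})}&\le C_1 .
\end{aligned}
\end{equation}
\item[(ii)] Every $(s,\gamma)$-solution on $[0,T]$ with these data coincides with it on $[0,\min(T,T_0)]$.
\item[(iii)] On the set of states satisfying \eqref{data}, the map from the data to the solution is continuous from $\mathbf H^s$ to $C([0,T_0];\mathbf H^s)$.
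\end{enumerate}
\end{theorem}

If $s>5/2$ we may take $\gamma<s-5/2$. All the H\"older conditions, on the data and on the solution, then follow from the Sobolev embedding. \emph{Thus the problem is well posed in the sense of Hadamard in $\mathbf H^s$ for every $s>5/2$, with unconditional uniqueness.}

\begin{theorem}\label{bkm}
Assume \eqref{sgamma}. Let $T^*<\infty$, and let $(f,u,H)$ be an $(s,\gamma)$-solution on $[0,T]$ for every $T<T^*$. Suppose that for some $\delta>0$ and $\gamma'\in(0,\gamma]$ we have, on $[0,T^*)$,
\[
|f|\le1-\delta,\qquad \sg\ge\delta I,\qquad \sup_t\big(\|f\|_{C^{1+\gamma'}}+\|u,H\|_{C^{\gamma'}}\big)<\infty .
\]
If
\begin{equation}\label{bkmint}
\int_0^{T^*}\big(\|\curl u,\curl H\|_{L^\infty}+\|\nabla'^2f,\nabla'\dt f\|_{L^\infty}\big)\,dt<\infty,
\end{equation}
then the solution continues beyond $T^*$ as an $(s,\gamma)$-solution.
\end{theorem}

The integral \eqref{bkmint} is scale invariant. Its first term is the one in the criteria of Beale, Kato and Majda \cite{BKM} and of Caflisch, Klapper and Steele \cite{CKS} for flows without a front.

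\begin{remark}
For $7/3<s\le5/2$, Theorem \ref{main} covers data that are not Lipschitz. Take $f_0$ small in $H^{s+1/2}$ with $\nabla'^2f_0\notin L^\infty$. Let $u_0=0$, $H_0^+=e_1+\nabla h^+$ and $H_0^-=e_2+\nabla h^-$, where the harmonic functions $h^\pm$ make $H_0^\pm$ tangent to the boundary. Then the curls vanish and $\sg_0$ is close to $I/2$. The equations $H_0^\pm\cdot N=0$ express $\nabla'f_0$ as a smooth function of the traces of $H_0^\pm$, so these fields cannot both be Lipschitz.

Some hypothesis on the curls is to be expected in this range, since the Euler equations are ill posed in $H^{5/2}(\R^3)$ \cite{BL}. We do not claim that $7/3$ is optimal.
\end{remark}

\subsubsection{Strategy of the proof}

We start from the structure found in \cite{SWZ}. The curls are transported, the front solves a wave equation, and the source of this equation gains one derivative from a cancellation between the two phases. We need this gain with a constant that is \emph{linear} in the Lipschitz norm of the solution. In the coordinates of Lemma \ref{lift} it follows from a reflection across $\Gamma$ (Section \ref{secpressure}).

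The Lipschitz norm is then controlled in $L^4$ in time by Tataru's Strichartz estimates \cite{Tat} for the front and by H\"older estimates for the curls (Section \ref{secfront}). The combination of tame and Strichartz estimates follows \cite{BC,Tat,ABZ}. The use of H\"older norms for the transported unknowns has a precedent for compressible flows in \cite{DLMS}.

Uniqueness raises a separate difficulty. The wave equation calls for an estimate of the difference of the fields at about the $H^{1/2}$ level, whereas $\omega$ need not be a multiplier of $H^{1/2}$ when $s<5/2$. In Section \ref{secdiff} we replace $H^{1/2+\eps}$ by a larger space with the same traces, on which H\"older functions act by multiplication. Finally, rough solutions are obtained as limits of the solutions of \cite{SWZ}. Strong convergence comes from slowly growing frequency weights, as in \cite{KT}.

\section{The functional framework}

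\subsection{Control of low order norms}

In Sections \ref{secdivcurl}--\ref{secdiff} we consider states such that
\begin{equation}\label{low}
|f|\le1-\delta,\qquad \|f\|_{C^{1+\gamma}}\le K,\qquad \|v,B\|_{C^\gamma}\le K',
\end{equation}
where $\psi$ is given by Lemma \ref{lift}. Unless otherwise stated, the constants $C$ and those implied by $\lesssim$ depend only on $\delta,K,K'$ and on the regularity indices. In particular $\|M\|_{C^\gamma(\overline\Omega)}+\|M^{-1}\|_{L^\infty}\lesssim1$.

\subsection{Spaces and product estimates}

Let $(\Delta_j)_{j\ge0}$ be an inhomogeneous Littlewood--Paley decomposition, and $S_j=\sum_{k\le j}\Delta_k$. A \emph{weight} is a sequence $\mu$ with $\mu_0=1$ and $1\le\mu_{j+1}/\mu_j\le2^{\gamma/2}$. We set
\[
\|y\|_{H^r_\mu}^2=\sum_j4^{jr}\mu_j^2\|\Delta_jy\|_{L^2}^2,\qquad \|y\|_{C^r_*}=\sup_j2^{jr}\|\Delta_jy\|_{L^\infty}.
\]
On slabs and half-spaces these spaces are defined by restriction, for all real $r$. The symbol $Y^r$ denotes either $H^r_\mu$, in which case $p:=2$, or $C^r_*$, in which case $p:=\infty$. For $r>1/p$ the trace space of $Y^r$ is $Y^{r-1/p}$. We refer to \cite{BCD,Tri} for the standard properties of these spaces when $\mu\equiv1$.

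Weights other than $\mu\equiv1$ serve only for compactness in Section \ref{secmain}. By Schur's test, a linear operator that is bounded from $H^{r+\tau}$ to $H^{r'+\tau}$ for some $\tau<0$ and some $\tau>\gamma/2$ is bounded from $H^r_\mu$ to $H^{r'}_\mu$, uniformly in $\mu$. This covers extensions, traces, and the Newton and Poisson integrals used below.

For $r>0$, multi-indices $a,b$ with $n=|a|+|b|$, and smooth $F$, we have
\begin{align}
\|\partial^ay\,\partial^bz\|_{Y^r}&\lesssim\|y\|_{L^\infty}\|z\|_{Y^{r+n}}+\|z\|_{L^\infty}\|y\|_{Y^{r+n}},\label{prod}\\
\|F(y)\|_{Y^r}&\le C(\|y\|_{L^\infty})\,(1+\|y\|_{Y^r}).\label{comp}
\end{align}
For \eqref{prod}, extend $y$ and $z$ and write the product as $\sum_k(\Delta_k\partial^ay\,S_k\partial^bz+S_{k-1}\partial^ay\,\Delta_k\partial^bz)$. The $k$-th term has spectrum in a ball of radius $C2^k$. Its $L^p$ norm is at most $C2^{kn}(\|z\|_{L^\infty}\|\Delta_ky\|_{L^p}+\|y\|_{L^\infty}\|\Delta_kz\|_{L^p})$, which suffices since $r>0$. Estimate \eqref{comp} follows from Meyer's formula $F(y)-F(0)=\sum_km_k\Delta_ky$ (see \cite[Chapter 2]{BCD}), because the linear operator $\sum_km_k\Delta_k$ is bounded on all Sobolev and Zygmund spaces of positive order. Applying \eqref{prod} first to $F(y)\partial_iy$ and then to its product with $\partial_jy$, we get, for vector-valued $y$ and $r>1$,
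\begin{equation}\label{quad}
\|F(y)\,\partial_iy_k\,\partial_jy_l\|_{Y^{r-1}}\le C(\|y\|_{L^\infty})\,\|\nabla y\|_{L^\infty}(1+\|y\|_{Y^r}).
\end{equation}

\section{Divergence and curl estimates}\label{secdivcurl}

In this section $Y^r=H^r_\mu$ with $r\ge1$, or $Y^r=C^r_*$ with $r>0$.

\subsection{The elliptic estimate}

The next two lemmas are of a classical kind. We prove them because the dependence on the coefficients matters.

\begin{lemma}\label{flat}
Let $\beta\in Y^r(\R^3_+)$ be a vector field supported in a fixed ball, and let $\mathfrak b\beta$ be the trace of either $\beta'$ or $\beta_3$. Then
\[
\|\beta\|_{Y^r}\lesssim\|\curl\beta,\dv\beta\|_{Y^{r-1}}+\|\mathfrak b\beta\|_{Y^{r-1/p}}+\|\beta\|_{L^p}.
\]
\end{lemma}

\begin{proof}
Let $c,d$ be extensions of $\curl\beta,\dv\beta$ to $\R^3$, with comparable norms and supports in a fixed ball. Put $\beta_0=\Delta^{-1}(\nabla d-\curl c)$ and $\pi=\Delta^{-1}\dv c$. These are $O(|x|^{-2})$ at infinity, and $\|\beta_0,\pi\|_{Y^r}\lesssim\|c,d\|_{Y^{r-1}}$. In $\R^3_+$ the field $a=\beta-\beta_0$ satisfies $\dv a=0$ and $\curl a=\nabla\pi$. Hence $a$ and $\pi$ are harmonic there, and they are the Poisson integrals of their traces. Replacing $\partial_3$ by $-|D'|$ gives, on the boundary,
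\[
|D'|a_1=-\partial_2\pi-\partial_1a_3,\qquad |D'|a_2=\partial_1\pi-\partial_2a_3,\qquad |D'|a_3=\partial_1a_1+\partial_2a_2 .
\]
So $\pi$ and $\mathfrak ba$ control the high frequencies of the trace of $a$ in $Y^{r-1/p}$. The low frequencies are controlled by the $L^p$ norm of the trace, which is at most $\eta\|\beta\|_{Y^r}+C_\eta\|\beta\|_{L^p}+C\|\beta_0\|_{Y^r}$ for any $\eta>0$. The Poisson integral maps $Y^{r-1/p}(\R^2)$ into $Y^r$ of any strip of finite width. We conclude by taking $\eta$ small.
\end{proof}

Now let $\beta$ be a vector field on $\Omega^+$, on $\Omega^-$, or on both. On each boundary plane, let $\mathfrak b\beta$ be either $\beta'$ or $(M\beta)_3$. If $\beta$ is defined on both sides, we also allow the choice $\mathfrak b\beta=([\beta'],[(M\beta)_3])$ on $\Gamma$.

\begin{lemma}\label{ell}
Let $M$ be any positive definite symmetric matrix field with $\|M\|_{C^\gamma}+\|M^{-1}\|_{L^\infty}\lesssim1$, continuous across $\Gamma$. If $M,\beta\in Y^r\cap L^\infty$, then
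\begin{equation}\label{ellest}
\|\beta\|_{Y^r}\lesssim\|\curl\beta,\dv(M\beta)\|_{Y^{r-1}}+\|\mathfrak b\beta\|_{Y^{r-1/p}}+\|M\|_{Y^r}\|\beta\|_{L^\infty}.
\end{equation}
If $M$ is Lipschitz and $\beta\in H^1$, then \eqref{ellest} holds for $Y^r=H^1$ with $\|M\|_{W^{1,\infty}}\|\beta\|_{L^2}$ as its last term.
\end{lemma}

\begin{proof}
Let $\chi$ belong to a smooth partition of unity whose supports have diameter at most $\ell<1/4$. Let $M_0$ be the value of $M$ at a point of the support. We regard $\chi\beta$ as a field on one or both sides of the nearest boundary plane.

Choose an upper triangular matrix $L$ with positive diagonal and $LM_0L^T=I$. The substitution $x\mapsto Lx$, $\beta\mapsto L^{-T}\beta$ preserves horizontal planes and replaces $M_0$ by $I$. Lemma \ref{flat} therefore holds with $\dv(M_0\,\cdot)$ and $(M_0\,\cdot)_3$. It also holds for the jump conditions. Indeed, if $M_0=I$, $\mathsf R=\operatorname{diag}(1,1,-1)$ and $\check\beta=\mathsf R\beta^-\circ\mathsf R$, then $\beta^+-\check\beta$ has tangential trace $[\beta']$ and $\beta^++\check\beta$ has normal trace $[\beta_3]$.

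Let $\tilde\chi$ be a cutoff at scale $\ell$ that equals one on the support of $\chi$. Then $M_0\chi\beta=\chi M\beta-\tilde\chi(M-M_0)\chi\beta$, and \eqref{prod} gives
\[
\|\tilde\chi(M-M_0)\chi\beta\|_{Y^r}\le C\ell^\gamma\|\chi\beta\|_{Y^r}+C_\ell\|M\|_{Y^r}\|\beta\|_{L^\infty},
\]
with $C$ independent of $\ell$. We fix $\ell$ so that the first term is absorbed, and sum over the partition. This yields \eqref{ellest} with the additional term $\|\beta,M\beta\|_{Y^{r-1}}$, which comes from $\nabla\chi$. That term is at most $\eta\|\beta,M\beta\|_{Y^r}+C_\eta\|\beta\|_{L^\infty}$, and it is removed by using \eqref{prod} and taking $\eta$ small. For the last assertion, use Leibniz' rule in place of \eqref{prod}.
\end{proof}

\subsection{Approximation by smooth states}

\begin{lemma}\label{approx}
Every $H^s$ state satisfying \eqref{low} is the limit in $\mathbf H^s$ of smooth states, such that $f_n,\theta_n$ are mollifications of $f,\theta$ by nonnegative kernels, $\|\omega_n\|_{L^\infty}\lesssim\|\omega\|_{L^\infty}$ and $\|\omega_n\|_{C^\gamma}\lesssim\|\omega\|_{C^\gamma}$.
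\end{lemma}

\begin{proof}
We treat $\alpha$ on $\Omega^+$; the other three fields are treated in the same way, with the same $f_n,\theta_n$. Pull back the one-form $\alpha$ by the map $x\mapsto(x',\frac12+(1-\frac1n)(x_3-\frac12))$. The result is defined near $\overline{\Omega^+}$. Mollifying it at a small enough scale, we get smooth fields $a_n\to\alpha$ in $H^s$. Both operations commute with the exterior derivative, so $\curl a_n$ obeys the two stated bounds.

Let $A_n,M_n$ correspond to $f_n$. As $\theta_n$ has mean zero, there is a smooth $\phi_n$ such that $\alpha_n=a_n+\nabla\phi_n$ satisfies \eqref{constr} with $M_n,\theta_n$. Since $M_na_n\to M\alpha$ in $H^s$ and $\theta_n\to\theta$ in $H^{s-1/2}$, the data of this Neumann problem tend to zero in $H^{s-1}\times H^{s-1/2}$. Hence $\nabla\phi_n\to0$ in $L^2$. Lemma \ref{ell} and the inequality $\|\cdot\|_{L^\infty}\le\eta\|\cdot\|_{H^s}+C_\eta\|\cdot\|_{L^2}$ give $\nabla\phi_n\to0$ in $H^s$. Take $V_n=A_n^T\alpha_n$.
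\end{proof}

For large $n$ these states satisfy \eqref{low} with $K'+1$ in place of $K'$.

\section{Elliptic estimates for the total pressure}\label{secpressure}

\subsection{The pressure of a state}

Given a state, let $\Pi_i$ be the $i$-th row of $\Pi=u\otimes u-H\otimes H$. Define $\phi_1,\phi_2\in H^1(\Omega)/\R$ and $\phi_3\in H^1_0(\Omega)$ by
\begin{equation}\label{phi}
\int_\Omega(\nabla\phi_i+\Pi_i)\cdot\nabla\varphi\,dx=0
\end{equation}
for all $\varphi$ in the same space as $\phi_i$. Put $q=\partial_i\phi_i$, a function of mean zero. If $\varphi$ is smooth and $\partial_3\varphi=0$ on $\Gamma_\pm$, two integrations by parts give
\[
\int_\Omega q\,\Delta\varphi\,dx=\int_\Omega\nabla\phi_i\cdot\nabla\partial_i\varphi\,dx=-\int_\Omega\Pi:\nabla^2\varphi\,dx .
\]
This identity determines $q$. The pressure of a solution satisfies it too: test the momentum equation with $\nabla\varphi$, and use \eqref{jump}, \eqref{wall} and $\int_\Omega u\cdot\nabla\varphi\,dx=0$. So the two pressures coincide.

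For a smooth state, $\phi_i$ is smooth up to the boundary on each side of the front. If $n$ is the unit normal, then $[\nabla\phi_i]=-[\Pi_i\cdot n]\,n$, so $[q]=-[\Pi n\cdot n]=0$. On $\Gamma_\pm$ we have $\partial_3q=\partial_3^2\phi_3=-\dv\Pi_3=0$. On each side, $\Delta q=-\partial_i(u+H)_j\,\partial_j(u-H)_i$. In the fixed domain this reads
\begin{equation}\label{eqQ}
\begin{gathered}
\dv(M\nabla Q)=S:=\epsilon_{ijk}\det(\nabla V_i,\nabla Z_j,\nabla\Psi_k)\quad\text{in }\Omega^\pm,\\
[Q]=0\quad\text{on }\Gamma,\qquad \partial_3Q=0\quad\text{on }\Gamma_\pm ,
\end{gathered}
\end{equation}
where $\epsilon_{ijk}$ is the alternating symbol.

\subsection{The tame estimates}

Set
\[
U=(v,B,Q,D\Psi,\psi[\theta]),\qquad \cR=-\tfrac12(\partial_3Q^++\partial_3Q^-)|_\Gamma,\qquad \cN(Y^r)=1+\|\omega\|_{Y^{r-1}}+\|\partial f\|_{Y^{r-1/p}} .
\]
Note that $A,M,W,\alpha$ are smooth functions of $U$. The quantities that we shall follow in time are
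\begin{gather*}
\cE=\cN(H^s),\qquad \cE_\mu=\cN(H^s_\mu),\qquad \cH=\cN(C^{1+\gamma}),\\
\cL=1+\|\nabla U\|_{L^\infty},\qquad \cB=1+\|\omega\|_{L^\infty}+\|\nabla'\partial f\|_{L^\infty}.
\end{gather*}

\begin{proposition}\label{static}
Every $H^s$ state with \eqref{low} satisfies \eqref{eqQ} and
\begin{equation}\label{Uest}
\|U\|_{C^\gamma}\lesssim1,\qquad \|U\|_{H^s}\lesssim\cE,\qquad \|U\|_{C^{1+\gamma}}\lesssim\cH,\qquad \|U\|_{C^1_*}\lesssim\cB .
\end{equation}
If $\cH<\infty$, then moreover
\begin{equation}\label{Rest}
\|\cR\|_{H^{s-1/2}}\lesssim\cL\,\cE .
\end{equation}
For an $H^{s+1}$ state we also have $\|U\|_{H^s_\mu}\lesssim\cE_\mu$ and $\|\cR\|_{H^{s-1/2}_\mu}\lesssim\cL\,\cE_\mu$.
\end{proposition}

The trace theorem applied to \eqref{Uest} would only place $\cR$ in $H^{s-3/2}$.

\begin{proof}
In Steps 1 and 2 the state is smooth.

\underline{Step 1.} Let $\beta=\nabla(\phi_i\circ\Psi)$ and $G=JA(\Pi_i\circ\Psi)$. By \eqref{phi}, $\curl\beta=0$ and $\dv(M\beta+G)=0$ in $\Omega^\pm$, while $[\beta']=0$ and $[(M\beta+G)_3]=0$ on $\Gamma$. On $\Gamma_\pm$ we have $(M\beta+G)_3=0$ if $i=1,2$, and $\beta'=0$ if $i=3$. Lemma \ref{ell} gives
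\[
\|\beta\|_{Y^r}\lesssim\|G\|_{Y^r}+\|M\|_{Y^r}\|\beta\|_{L^\infty}.
\]
Also $\|\beta\|_{L^2}\lesssim\|G\|_{L^2}\lesssim1$. Take first $Y^r=C^\gamma$ and interpolate $L^\infty$ between $L^2$ and $C^\gamma$. This gives $\|\beta\|_{C^\gamma}\lesssim1$, hence the first bound in \eqref{Uest}. For the other spaces, \eqref{prod} and \eqref{comp} now yield
\[
\|Q\|_{Y^r}\lesssim1+\|v,B,D\Psi\|_{Y^r}.
\]
By Lemma \ref{lift}, $\|D\Psi,\psi[\theta]\|_{Y^r}\lesssim\cN(Y^r)$. By Lemma \ref{ell} and \eqref{constr}, $\|\alpha\|_{Y^r}\lesssim\cN(Y^r)$. Since $V=A^T\alpha$, we conclude that $\|U\|_{Y^r}\lesssim\cN(Y^r)$. This proves all the bounds on $U$, because $\cN(C^1_*)\lesssim\cB$.

\underline{Step 2.} With $\mathsf R=\operatorname{diag}(1,1,-1)$, define on $\Omega^+$
\[
\check Q=Q^-\circ\mathsf R,\qquad \check S=S^-\circ\mathsf R,\qquad \check M=\mathsf R\,(M\circ\mathsf R)\,\mathsf R,\qquad m=M-\check M .
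\]
Then $\dv(\check M\nabla\check Q)=\check S$. By \eqref{Mnormal}, $m$ vanishes on $\partial\Omega^+$. For each entry $m_{ij}$, the field $\beta=m_{ij}\nabla\check Q$ therefore satisfies
\begin{equation}\label{mtrick}
\curl\beta=\nabla m_{ij}\times\nabla\check Q,\qquad \dv(\check M\beta)=m_{ij}\check S+\nabla m_{ij}\cdot\check M\nabla\check Q,\qquad \beta|_{\partial\Omega^+}=0 .
\end{equation}
These right sides, as well as $S^+$ and $\check S$, are sums of terms of the form \eqref{quad} with $y=(U,U\circ\mathsf R)$. Their $H^{s-1}_\mu$ norms are thus $\lesssim\cL\cE_\mu$. Since $\|\beta\|_{L^\infty}\lesssim\cL$, Lemma \ref{ell} applied with $\check M$ gives
\[
\|m\nabla\check Q\|_{H^s_\mu}\lesssim\cL\cE_\mu .
\]
The function $d=Q^+-\check Q$ solves
\begin{equation}\label{odd}
\dv(M\nabla d)=S^+-\check S-\dv(m\nabla\check Q),\qquad \nabla'd|_\Gamma=0,\qquad \partial_3d|_{\Gamma_+}=0 .
\end{equation}
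A second use of Lemma \ref{ell} gives $\|\nabla d\|_{H^s_\mu}\lesssim\cL\cE_\mu$. As $\partial_3d=-2\cR$ on $\Gamma$, the bounds on $\cR$ follow.

\underline{Step 3.} For a general state, use the approximations of Lemma \ref{approx}. When \eqref{phi} is written in the fixed domain, its coefficients and data converge uniformly. So $Q_n\to Q$ in $L^2$. We have $\cE_n\to\cE$, $\cH_n\lesssim\cH$ and $\cB_n\lesssim\cB$, so that \eqref{Uest} and \eqref{eqQ} pass to the limit. If $\cH<\infty$, then $U_n$ is bounded in $C^{1+\gamma}$ and hence converges in $C^1$. Thus $\cL_n\to\cL$ and $\cR_n\to\cR$ uniformly, which proves \eqref{Rest}. For an $H^{s+1}$ state, approximate in $\mathbf H^{s+1}$; then $\cE_\mu$ converges as well.
\end{proof}

Interpolation between $C^\gamma$ and $C^{1+\gamma}$, and the bound $\|\nabla U\|_{L^\infty}\lesssim n\|U\|_{C^1_*}+2^{-n\gamma}\|U\|_{C^{1+\gamma}}$ for integers $n\ge1$, give respectively
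\begin{equation}\label{Lest}
\cL\lesssim\cH^{1-\gamma},\qquad \cL\lesssim\cB\log(e+\cH/\cB).
\end{equation}
Along a solution, \eqref{eqV} and \eqref{prod} give
\begin{equation}\label{dtest}
\|\dt v,\dt B\|_{L^\infty}\lesssim\cL,\qquad \|\dt v,\dt B\|_{C^\gamma}\lesssim\cH,\qquad \|\dt v,\dt B\|_{H^{s-1}}\lesssim\cE .
\end{equation}

\section{Estimates of the front and of the curl}\label{secfront}

This section is devoted to the following statement.

\begin{proposition}\label{dyn}
Consider an $(s,\gamma)$-solution on $[0,T]$, $T\le1$, that satisfies \eqref{low} and $\sg\ge\delta I$. Put $\Lambda(t)=\int_0^t\cL$ and $\Lambda=\Lambda(T)$. Then
\begin{align}
\sup_{[0,T]}\cE&\le Ce^{C\Lambda}\cE(0),\label{energy}\\
\sup_{[0,T]}\|\omega\|_{C^\gamma}+\|\cH\|_{L^4(0,T)}&\le Ce^{C\Lambda}\big(\cE(0)+\|\omega(0)\|_{C^\gamma}\big)^C.\label{holder}
\end{align}
If the solution is bounded in $\mathbf H^{s+1}$, then $\sup\cE_\mu\le C'\cE_\mu(0)$, where $C'$ depends in addition on a bound for $\int_0^T\cH$.
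\end{proposition}

\subsection{The wave equation for the front}

On $\Gamma$ we apply $\dt+Z'\cdot\nabla'$ to the relation $V\cdot N=\dt f$, and use \eqref{eqV} and $AN=e_3$. On each side this gives
\begin{equation}\label{Ppm}
P^\pm f:=\dt^2f+2(v^\pm)'\cdot\nabla'\dt f+(v'\otimes v'-B'\otimes B')^\pm:\nabla'^2f=-\partial_3Q^\pm .
\end{equation}
With $\sw=\frac12(v^++v^-)'$, the average of these two equations is the equation of \cite{SWZ}:
\begin{equation}\label{wave}
Pf:=\dt^2f+2\sw\cdot\nabla'\dt f+(\sw\otimes\sw-\sg):\nabla'^2f=\cR .
\end{equation}
From now on $\partial=(\dt,\nabla')$ for functions on $\Gamma$. By \eqref{dtest}, $\|\partial\sw,\partial\sg\|_{L^\infty}\lesssim\cL$. Hence $Py=(\dt+\sw\cdot\nabla')^2y-\nabla'\cdot(\sg\nabla'y)+O(\cL|\nabla'y|)$. Differentiating $\int(|\dt y+\sw\cdot\nabla'y|^2+\sg\nabla'y\cdot\nabla'y)\,dx'$ in time, we get
\begin{equation}\label{linwave}
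\|\partial y(t)\|_{L^2}\lesssim e^{C\Lambda(t)}\|\partial y(0)\|_{L^2}+\int_0^te^{C(\Lambda(t)-\Lambda(t'))}\|Py(t')\|_{L^2}\,dt'.
\end{equation}
We use this for $f_j=\Delta_jf$. Bony's decomposition gives the standard commutator bound
\begin{equation}\label{commut}
\|[\Delta_j,a]\nabla'z\|_{L^2}\lesssim\|a\|_{W^{1,\infty}}\sum_{|k-j|\le C}\|\Delta_kz\|_{L^2}+\sum_{k\ge j-C}\|\Delta_ka\;S_{k+2}\nabla'z\|_{L^2}.
\end{equation}
Let $a$ be a coefficient of $P$ and $z=\partial f$. The terms of the last sum are then $\lesssim\cL\|\Delta_ka\|_{L^2}$, and $\|a\|_{H^{s-1/2}_\mu}\lesssim\cE_\mu$. With Proposition \ref{static} we obtain
\begin{equation}\label{Pfj}
\big\|\big(2^{j(s-1/2)}\mu_j\|Pf_j\|_{L^2}\big)_j\big\|_{\ell^2}\lesssim\cL\cE_\mu .
\end{equation}
Here and in the next subsection, $\mu\equiv1$ unless the solution is bounded in $\mathbf H^{s+1}$.

\subsection{The Sobolev estimate}

Write $s-1=n+\tau$, with $n$ an integer and $0<\tau\le1$. For $|a|\le n$, the commutator $[\partial^a,W\cdot\nabla]\omega$ is a sum of terms $\partial^{a'}\nabla W\,\partial^{a''}\omega$ with $|a'|+|a''|=|a|$. So \eqref{eqomega}, \eqref{prod} and \eqref{quad} give
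\[
\|(\dt+W\cdot\nabla)\partial^a\omega\|_{H^\tau_\mu}\lesssim\cL\cE_\mu .
\]
The field $W\in L^1(0,T;C^{1+\gamma})$ is tangent to $\partial\Omega^\pm$, so its flow preserves $\Omega^\pm$. Composition with the flow between the times $t'$ and $t$ has norm $\lesssim e^{C|\Lambda(t)-\Lambda(t')|}$ on $L^2$ and $H^1$, hence on $H^\tau$. We integrate along the flow, and add the $\ell^2$ sum of the estimates \eqref{linwave} for $2^{j(s-1/2)}f_j$. By \eqref{Pfj},
\[
\cE(t)\lesssim e^{C\Lambda(t)}\cE(0)+\int_0^te^{C(\Lambda(t)-\Lambda(t'))}\cL(t')\cE(t')\,dt'.
\]
Gronwall's lemma gives \eqref{energy}.

The differential of the flow is bounded in $C^\gamma$ in terms of $\int\cH$. Composition with the flow is therefore bounded on $H^r$ for $0\le r<1+\gamma$, and thus on $H^\tau_\mu$. The same argument then proves the bound on $\cE_\mu$.

\subsection{The Strichartz estimate}

Let $p_1>4$ and $p_2<\infty$ satisfy $2/p_1+1/p_2=1/2$, and put $\rho=1-2/p_2-1/p_1$. We use the following case of Tataru's theorem \cite[Theorem 1.1]{Tat}.

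\smallskip
\emph{Let $(g^{ab})_{0\le a,b\le2}$ be a symmetric matrix field of signature $(1,2)$ on $[0,T]\times\R^2$, $T\le1$, with $g^{00}=1$ and with $g,g^{-1}$ bounded. Suppose that $\|\partial^2g\|_{L^1L^\infty}\le\nu^2$, where $\nu\ge1$. If $y$ has spatial spectrum in $|\xi|\sim\lambda$, then}
\begin{equation}\label{tataru}
\lambda^{1-\rho}\|y\|_{L^{p_1}L^{p_2}}\lesssim\nu^{1/p_1}\Big(\|\partial y\|_{L^\infty L^2}+\nu^{-1}\|\partial_a(g^{ab}\partial_by)\|_{L^1L^2}\Big).
\end{equation}

\noindent The constant depends only on $p_1$ and the bounds for $g,g^{-1}$. The case $T<1$ follows from the case $T=1$ by scaling.

We apply this after smoothing the coefficients, as in \cite{Tat}. Let $\lambda=2^j$. By \eqref{energy} and \eqref{Pfj},
\[
\cM_j:=\|\partial f_j\|_{L^\infty L^2}+\|Pf_j\|_{L^1L^2}\lesssim\lambda^{1/2-s}e^{C\Lambda}\cE(0).
\]
We claim that
\begin{equation}\label{dyadic}
\|\partial f_j\|_{L^{p_1}L^\infty}\lesssim(1+\Lambda)\,\lambda^{1-\frac2{3p_1}}\cM_j .
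\end{equation}
For bounded $j$ this is Bernstein's inequality, so let $j$ be large. Extend $\sw,\sg$ to even $2T$-periodic functions of $t$, and mollify them in $(t,x')$ at the scale $\lambda^{-2/3}$ with a nonnegative kernel. This preserves $\sg\ge\delta I$. Let $g$ be the coefficient matrix of $P$, and $g_\lambda$ the one built in the same way from the mollified $\sw,\sg$. Then $g^{00}=g_\lambda^{00}=1$ and
\[
\lambda^{2/3}\|g-g_\lambda\|_{L^1L^\infty}+\|\partial g_\lambda\|_{L^1L^\infty}+\lambda^{-2/3}\|\partial^2g_\lambda\|_{L^1L^\infty}\lesssim\Lambda .
\]
Let $\chi$ be a Schwartz function on $\R^2$ with compact spectrum and $\chi\ge1$ on a period cell. Put $y=\chi f_j$ and $\nu=C\lambda^{1/3}(1+\Lambda)$. The bounds above give $\|\partial^2g_\lambda\|_{L^1L^\infty}\le\nu^2$ and $\|\partial_a(g_\lambda^{ab}\partial_by)\|_{L^1L^2}\lesssim\nu\cM_j$. By \eqref{tataru} and Bernstein's inequality,
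\[
\lambda\|f_j\|_{L^{p_1}L^\infty}\lesssim\lambda^{1-1/p_1}\nu^{1/p_1}\cM_j .
\]
This proves \eqref{dyadic} for $\nabla'f_j$.

For $\dt f_j$, let $\|\cdot\|$ denote the $L^{p_1}L^\infty$ norm, and let $h=c/\lambda$ with $c$ small. If $T<2h$, then $\|\dt f_j\|\lesssim h^{1/p_1}\lambda\cM_j$, which is enough. Otherwise, let $\tilde\Delta_j$ be a dyadic cutoff with $\tilde\Delta_j\Delta_j=\Delta_j$, and write $\dt^2f_j=F_1+F_2$ with $F_2=\tilde\Delta_jPf_j$. Then $\|F_1\|\lesssim\lambda\|\dt f_j\|+\lambda^2\|f_j\|$ and $\|F_2\|_{L^1L^\infty}\lesssim\lambda\cM_j$. Taylor's formula with step $\pm h$ gives
\[
\|\dt f_j\|\lesssim h^{-1}\|f_j\|+h\|F_1\|+h^{1/p_1}\|F_2\|_{L^1L^\infty}.
\]
For small $c$ the term $h\lambda\|\dt f_j\|$ is absorbed, and \eqref{dyadic} follows.

Since $\gamma<s-7/3$, we can choose $p_1>4$ so close to $4$ that $\frac52+\gamma-s-\frac2{3p_1}<0$. Multiplying \eqref{dyadic} by $\lambda^{1+\gamma}$ and summing over $j$, we obtain
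\begin{equation}\label{strich}
\|\partial f\|_{L^4(0,T;C^{1+\gamma})}\lesssim e^{C\Lambda}\cE(0).
\end{equation}

\subsection{The H\"older estimate for the curl}

Put $\varpi=1+\sup_{[0,T]}\|\omega\|_{C^\gamma}$, which is finite, and $\varphi=1+\|\partial f\|_{C^{1+\gamma}}$. By \eqref{quad}, the right side of \eqref{eqomega} has $C^\gamma$ norm $\lesssim\cL\cH=\cL\|\omega\|_{C^\gamma}+\cL\varphi$. Integration along the flow and Gronwall's lemma give
\[
\varpi\lesssim e^{C\Lambda}\Big(1+\|\omega(0)\|_{C^\gamma}+\int_0^T\cL\varphi\,dt\Big).
\]
By \eqref{Lest}, $\cL\lesssim\varpi^{1-\gamma}\varphi$. Therefore
\[
\varpi^\gamma\lesssim e^{C\Lambda}\big(1+\|\omega(0)\|_{C^\gamma}+\|\varphi\|_{L^2(0,T)}^2\big).
\]
With \eqref{strich} this proves \eqref{holder}, and Proposition \ref{dyn} is established.

\section{Estimate of the difference of two solutions}\label{secdiff}

\subsection{The space for the difference}

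Set
\[
\vartheta=\gamma/4,\qquad \sigma=(1-\vartheta)/2,\qquad \eps=\vartheta^2/2,
\]
so that $(1-\vartheta)\sigma+\vartheta=\frac12+\eps$. On $\Omega^\pm$, let $X_0$ be the space with norm $\||x_3|^{-\sigma}y\|_{L^2}$. As $\sigma<1/2$, Hardy's inequality gives $H^\sigma\subset X_0\subset L^2$. Our space is the real interpolation space $X=(X_0,H^1)_{\vartheta,2}$:
\[
\|y\|_X^2=\|y\|_{X_0}^2+\int_0^1\tau^{-2\vartheta}\mathsf K(\tau,y)^2\,\frac{d\tau}\tau,\qquad \mathsf K(\tau,y)=\inf_{y=y_0+y_1}\big(\|y_0\|_{X_0}+\tau\|y_1\|_{H^1}\big).
\]

\begin{lemma}\label{spaceX}
The following properties hold on each of $\Omega^\pm$.
\begin{enumerate}
\item[(i)] $H^{1/2+\eps}\subset X$, and $\|y\|_{H^\eps(\Gamma)}\lesssim\|y\|_X$ for $y\in H^1$.
\item[(ii)] $\|by\|_X\lesssim\|b\|_{C^{\gamma/2}}\|y\|_X$.
\item[(iii)] Composition with a bi-Lipschitz map of $\overline{\Omega^\pm}$ onto itself that preserves $\Gamma$ is bounded on $X$.
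\item[(iv)] Let $\phi\in H^1$ and $\nabla\phi,F\in X$. Suppose that $\int(M\nabla\phi+F)\cdot\nabla\varphi\,dx=0$ for all $\varphi\in H^1$, or that $\phi|_\Gamma=0$ and this holds for all $\varphi\in H^1$ with $\varphi|_\Gamma=0$. Then $\|\nabla\phi\|_X\lesssim\|F\|_X$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work on $\Omega^+$.

(i) We have $H^{1/2+\eps}=(H^\sigma,H^1)_{\vartheta,2}\subset X$. Let $I_ky=2^k\int_0^{2^{-k}}y\,dx_3$ and
\[
n_k(y)=\|\Delta_kI_ky\|_{L^2(\T^2)}+\|I_{k+1}y-I_ky\|_{L^2(\T^2)} .
\]
By the Cauchy--Schwarz inequality, $n_k(y)\lesssim2^{k(1/2-\sigma)}\|y\|_{X_0}$ and $n_k(y)\lesssim2^{-k/2}\|y\|_{H^1}$. Hence
\[
n_k(y)\lesssim2^{k(1/2-\sigma)}\mathsf K(2^{-k(1-\sigma)},y)=2^{-k\eps}c_k,\qquad \|c\|_{\ell^2}\lesssim\|y\|_X .
\]
Since $I_ky\to y|_\Gamma$, we have $\|\Delta_j(y|_\Gamma)\|_{L^2}\lesssim\sum_{k\ge j}n_k(y)$. The trace estimate follows.

(ii) Let $y=y_0+y_1$ attain $\mathsf K(\tau,y)$ within a factor $2$, so that $\|y_1\|_{X_0}\le3\|y\|_{X_0}$. Let $b_\tau$ be a mollification of an extension of $b$ at the scale $\tau$. The splitting $by=(by_0+(b-b_\tau)y_1)+b_\tau y_1$ gives
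\[
\mathsf K(\tau,by)\lesssim\|b\|_{C^{\gamma/2}}\big(\mathsf K(\tau,y)+\tau^{\gamma/2}\|y\|_{X_0}\big).
\]
This suffices because $\vartheta<\gamma/2$.

(iii) Such a map changes the distance to $\Gamma$ by a bounded factor. So it acts boundedly on $X_0$ and on $H^1$.

(iv) Consider first $M=I$ on a half-space. By even or odd reflection, the map $F\mapsto\nabla\phi$ is given by double Riesz transforms. It is bounded on $L^2$ and on $L^2(|x_3|^{-2\sigma}dx)$, since $|x_3|^{-2\sigma}$ is an $A_2$ weight \cite[Chapter V]{Stein}. It is bounded on $H^1$ of the half-space, because it commutes with $\nabla'$ and the equation gives $\partial_3^2\phi$. The linear substitution in the proof of Lemma \ref{ell} extends these facts to any constant matrix $M_0$. Interpolation gives the corresponding bound in $X$ for localized data.

In general, normalize $\phi$ to have mean zero in the first case. Then $\|\phi\|_{H^1}\lesssim\|F\|_{L^2}$ in both cases. With $\chi,\tilde\chi,M_0$ as in the proof of Lemma \ref{ell}, put
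\[
F_\chi=\chi F+\tilde\chi(M-M_0)\nabla(\chi\phi)-\phi M\nabla\chi .
\]
Then $M_0\nabla(\chi\phi)+F_\chi=\chi(M\nabla\phi+F)$. So $\chi\phi$ solves a half-space problem with the matrix $M_0$, the datum $F_\chi$, and the additional source $\nabla\chi\cdot(M\nabla\phi+F)\in L^2$. The contribution of this source to $\nabla(\chi\phi)$ is bounded in $H^1$. By (ii),
\[
\|\nabla(\chi\phi)\|_X\le C\ell^{\gamma/2}\|\nabla(\chi\phi)\|_X+C_\ell\|F\|_X .
\]
We fix $\ell$ small and sum over the partition.
\end{proof}

\subsection{The Dirichlet--Neumann operators}

Fix a state with $\cH<\infty$, so that $M$ is Lipschitz. For $g\in H^{3/2}(\Gamma)$ let $h^\pm\in H^2(\Omega^\pm)$ solve
\begin{equation}\label{harm}
\dv(M\nabla h^\pm)=0,\qquad h^\pm|_\Gamma=g,\qquad \partial_3h^\pm|_{\Gamma_\pm}=0 .
\end{equation}
Put $\cG^\pm g=\mp\partial_3h^\pm|_\Gamma$. By \eqref{Mnormal} and Green's formula, $\cG^\pm$ are symmetric in $L^2(\T^2)$.

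\begin{lemma}\label{DN}
We have $\|(\cG^+-\cG^-)g\|_{H^\eps}\lesssim\cL^2\|(\cG^++\cG^-)g\|_{H^{\eps-1}}$.
\end{lemma}

\begin{proof}
We may assume that $g$ has mean zero. Equations \eqref{mtrick} and \eqref{odd} hold with $h$ in place of $Q$ and with $S=0$. Applying the $H^1$ case of Lemma \ref{ell} to each of them, we get
\[
\|(\cG^+-\cG^-)g\|_{H^{1/2}}\lesssim\cL\|\nabla h\|_{L^2}\lesssim\cL\|g\|_{H^{1/2}} .
\]
By symmetry the same bound holds in $H^{-1/2}$, and by interpolation in $H^\eps$.

The equation $(\cG^++\cG^-)g=k$ says that $\int_\Omega M\nabla h\cdot\nabla\varphi\,dx=\int_\Gamma k\varphi\,dx'$ for all $\varphi\in H^1(\Omega)$. On functions of mean zero, $k\mapsto g$ is thus bounded from $H^{-1/2}$ to $H^{1/2}$. Tangential difference quotients show that it maps $H^{1/2}$ to $H^{3/2}$ with norm $\lesssim\cL$. By symmetry it maps $H^{-3/2}$ to $H^{-1/2}$ with the same norm. Interpolation gives $\|g\|_{H^\eps}\lesssim\cL\|k\|_{H^{\eps-1}}$.
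\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{unique}
Two $(s,\gamma)$-solutions on $[0,T]$ with the same data coincide if $\sg$ is uniformly positive definite for one of them.
\end{proposition}

\begin{proof}
Choose $\delta,K,K'$ so that both solutions satisfy \eqref{low}, with the same $\psi$, and the first satisfies $\sg\ge\delta I$. We mark the second solution with a bar and differences with a dot, as in $\dot V=V-\bar V$. In this proof $\cH$ is the sum of the two quantities of that name, and constants may depend on $T$ and $\int_0^T\cH$. Set
\[
\cD_0=\|\dot f\|_{H^{1+\eps}}+\|\dot\theta\|_{H^\eps},\qquad \cD=\cD_0+\|\dot v,\dot B\|_X .
\]
These are bounded functions of time. By Lemma \ref{lift} and Lemma \ref{spaceX}(i),(ii),
\begin{equation}\label{coefdiff}
\|D\dot\Psi,\dot A,\dot M\|_X\lesssim\cD_0,\qquad \|\dot W\|_X+\|\dot v,\dot B\|_{H^\eps(\Gamma)}\lesssim\cD,\qquad \cD\lesssim\cD_0+\|\dot\alpha\|_X .
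\end{equation}

\underline{Step 1: the fields.} Subtracting the equations \eqref{eqalpha}, we find a function $\pi\in L^1(0,T;C^1)$ such that
\[
\dt\dot\alpha+\curl\dot\alpha\times W+\nabla(W\cdot\dot\alpha)=G+\nabla\pi,\qquad G:=-\bar\omega\times\dot W+\dot V_i\nabla Z_i-\dot Z_i\nabla\bar V_i .
\]
By Lemma \ref{spaceX}(ii), $\|G\|_X\lesssim\cH\cD$. Let $\Phi_t$ be the flow of $W$, and $\Phi_t^*\beta=(D\Phi_t)^T\beta\circ\Phi_t$. The equation says that $\dt(\Phi_t^*\dot\alpha)=\Phi_t^*G+\nabla(\pi\circ\Phi_t)$. The operator $\Phi_t^*$ and its inverse map gradients to gradients, and they are bounded on $X$ by Lemma \ref{spaceX}(ii),(iii). Hence
\[
\dot\alpha(t)=\beta+\nabla\phi,\qquad \|\beta\|_X\lesssim\int_0^t\cH\cD\,dt',\qquad \nabla\phi\in X.
\]
Let $\Delta k=0$ in $\Omega^\pm$, with $\partial_3k=\dot\theta$ on $\Gamma$ and $\partial_3k=0$ on $\Gamma_\pm$. This is solvable since $\dot\theta$ has mean zero, and $\|\nabla k\|_{H^{1/2+\eps}}\lesssim\cD_0$. By \eqref{constr}, $\phi$ satisfies the first hypothesis of Lemma \ref{spaceX}(iv) with $F=M\beta+\dot M\bar\alpha-\nabla k$. With \eqref{coefdiff} we obtain
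\begin{equation}\label{diff1}
\cD(t)\lesssim\cD_0(t)+\int_0^t\cH\cD\,dt'.
\end{equation}

\underline{Step 2: the pressure.} Fix a time at which $\cH<\infty$. Cross products of gradients are divergence free, so $\dot S=\dv F$ with
\[
F=\epsilon_{ijk}\big(\dot V_i\,\nabla Z_j\times\nabla\Psi_k-\dot Z_j\,\nabla\bar V_i\times\nabla\Psi_k+\bar V_i\,\nabla\bar Z_j\times\nabla\dot\Psi_k\big).
\]
On $\Gamma_\pm$ we have $F_3=0$. Indeed, $F_3$ contains only tangential derivatives, one of $i,j,k$ equals $3$, and on the walls $V_3=Z_3=0$ and $\Psi_3$ is constant for both solutions.

Write $\dot Q=h+z$, where $h$ solves \eqref{harm} with $g=\dot Q|_\Gamma$. Then $z\in H^2(\Omega^\pm)$ vanishes on $\Gamma$, and
\[
\dv(M\nabla z+\dot M\nabla\bar Q-F)=0
\]
with zero flux through $\Gamma_\pm$. Since $\|F,\dot M\nabla\bar Q\|_X\lesssim\cH\cD$, Lemma \ref{spaceX}(iv),(i) gives
\[
\|\partial_3z^\pm\|_{H^\eps(\Gamma)}\lesssim\cH\cD .
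\]

Let $\dot P^\pm=P^\pm-\bar P^\pm$. Functions in $C^\gamma$ multiply $H^\eps(\Gamma)$, so \eqref{coefdiff} gives
\begin{equation}\label{dotP}
\|\dot P^\pm\bar f\|_{H^\eps}\lesssim\cH\cD .
\end{equation}
By \eqref{Ppm}, $-[\partial_3\dot Q]=(P^+-P^-)\dot f+(\dot P^+-\dot P^-)\bar f$. The first expression on the right contains no $\dt^2\dot f$. It is a sum of terms $a\nabla'\partial\dot f=\nabla'(a\,\partial\dot f)-\nabla'a\,\partial\dot f$ with $\|a\|_{W^{1,\infty}}\lesssim\cH$. Hence $\|[\partial_3\dot Q]\|_{H^{\eps-1}}\lesssim\cH\cD$. Now
\[
(\cG^++\cG^-)g=[\partial_3z]-[\partial_3\dot Q],\qquad 2\dot\cR=(\cG^+-\cG^-)g-\partial_3z^+-\partial_3z^- .
\]
Lemma \ref{DN} therefore yields
\begin{equation}\label{dotR}
\|\dot\cR\|_{H^\eps}\lesssim\cH^3\cD .
\end{equation}

\underline{Step 3: the front.} We have $P\dot f=\dot\cR-\frac12(\dot P^++\dot P^-)\bar f$. Use \eqref{commut} for $\partial\dot f$, and bound the terms of its last sum by $C\cL\sum_{l\le k+2}2^{l-k}\|\Delta_l\partial\dot f\|_{L^2}$. As $0<\eps<1$, this and \eqref{dotP}, \eqref{dotR} give
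\[
\big\|\big(2^{j\eps}\|P\Delta_j\dot f\|_{L^2}\big)_j\big\|_{\ell^2}\lesssim\cH^3\cD .
\]
Since $\dot f$ has mean zero, \eqref{linwave} gives $\cD_0(t)\lesssim\int_0^t\cH^3\cD\,dt'$. By \eqref{diff1}, the same bound holds for $\cD(t)$. The function $\cH^3$ is integrable, so $\cD=0$ by Gronwall's lemma.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secmain}

We use the existence theorem of Sun, Wang and Zhang \cite[Theorem 1.1]{SWZ} in the following form.

\smallskip
\emph{If $k\ge3$ is an integer, every $H^k$ state whose matrix $\sg$ is everywhere positive definite is the initial value of a solution on some interval $[0,T]$, $T>0$, on which $\|(f,u,H)\|_k$ is bounded and $\sup|f|<1$.}
\smallskip

Call an $H^s$ state \emph{admissible} if
\[
|f|\le1-2\delta,\quad \sg\ge\tfrac32\delta I,\quad \|f\|_{C^{1+\gamma}}\le K-1,\quad \|v,B\|_{C^\gamma}\le K'-1,\quad \cE+\|\omega\|_{C^\gamma}\le R'.
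\]
We choose $K$, which fixes $\psi$, then $K'$, and then $R'$, all depending only on $s,\gamma,\delta,R$. We take them so large that each state with \eqref{data} is admissible, and so are its approximations from Lemma \ref{approx} for large $n$.

\underline{Step 1: the a priori estimate.} Consider an $(s,\gamma)$-solution on $[0,T]$, $T\le1$, with admissible data. Let $[0,T']$ be the largest subinterval on which \eqref{low}, $\sg\ge\delta I$ and $\Lambda(t)\le1$ hold. By continuity $T'>0$. Proposition \ref{dyn} gives
\begin{equation}\label{apriori}
\sup_{[0,T']}\big(\cE+\|\omega\|_{C^\gamma}\big)+\|\cH\|_{L^4(0,T')}\le C_0,
\end{equation}
with $C_0$ depending only on $s,\gamma,\delta,R$. By \eqref{Lest} and \eqref{dtest}, for $t\le T'$,
\[
\Lambda(t)+\|f(t)-f(0)\|_{C^{1+\gamma}}+\|(v,B)(t)-(v,B)(0)\|_{C^\gamma}\lesssim\int_0^t\cH\,dt'\le C_0\,t^{3/4}.
\]
Hence there is $T_0\in(0,1)$, depending only on $s,\gamma,\delta,R$, such that all the inequalities defining $T'$ are strict for $t\le\min(T',T_0)$. It follows that $T'\ge\min(T,T_0)$.

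\underline{Step 2: smooth data.} Fix an integer $k\ge s+1$. A smooth admissible state generates a solution that is locally bounded in $\mathbf H^k$ on a maximal interval $[0,T_k)$. Suppose that $T_k\le T_0$. By Step 1 we may use \eqref{energy} with $k$ in place of $s$. So the solution is bounded in $\mathbf H^k$ on $[0,T_k)$, and by \eqref{dtest} it is Lipschitz in time with values in $\mathbf H^{k-1}$. It has a limit at $T_k$, which is an $H^k$ state with $\sg\ge\delta I$. The existence theorem then continues the solution past $T_k$, a contradiction. Thus $T_k>T_0$.

\underline{Step 3: existence and uniqueness.} Take any sequence of smooth admissible states that converges in $\mathbf H^s$ to a state satisfying \eqref{data}. The Littlewood--Paley tails of a convergent sequence are uniformly small. So there is a weight with $\mu_j\to\infty$ for which $\cE_\mu(0)$ is bounded along the sequence.

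By \eqref{apriori} and Propositions \ref{static} and \ref{dyn}, the corresponding solutions $(f_n,v_n,B_n)$ are bounded in $H^{s+1/2}_\mu\times H^s_\mu\times H^s_\mu$, uniformly on $[0,T_0]$. This space embeds compactly in $\mathbf H^s$. By \eqref{dtest}, the solutions are also uniformly Lipschitz in time with values in $\mathbf H^{s-1}$. The Arzel\`a--Ascoli theorem gives a subsequence that converges in $C([0,T_0];\mathbf H^s)$. We may assume that $Q_n$ converges weakly-$*$ in $L^\infty(0,T_0;H^s)$.

We can then pass to the limit in \eqref{constr}, \eqref{eqV}, $\dt f=\theta$ and $[Q]=0$. By lower semicontinuity the limit satisfies \eqref{low}, $\sg\ge\delta I$ and \eqref{apriori} on $[0,T_0]$. It is therefore an $(s,\gamma)$-solution, and \eqref{final} follows from \eqref{Uest}. Together with Lemma \ref{approx} this proves (i). Assertion (ii) follows from Proposition \ref{unique}. In particular, the whole sequence converges.

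\underline{Step 4: continuous dependence.} Let data $d_n\to d$ in $\mathbf H^s$, all satisfying \eqref{data}. By Step 3 there is a smooth admissible state $d_n'$ within $1/n$ of $d_n$, whose solution is within $1/n$ of that of $d_n$ in $C([0,T_0];\mathbf H^s)$. Then $d_n'\to d$. By Step 3 again, the solutions with data $d_n'$ converge to the solution with data $d$. This proves (iii). \qed

\section{Proof of Theorem \ref{bkm}}

Suppose first that $\gamma'=\gamma$. Then \eqref{low} holds on $[0,T^*)$ for suitable $K,K'$, and $\cB$ is integrable by \eqref{bkmint}. For $\max(0,T^*-1)\le t_0<t<T^*$ put
\[
b=\int_{t_0}^{T^*}\cB\,dt',\qquad \Lambda=\int_{t_0}^t\cL\,dt'<\infty .
\]
Estimate \eqref{holder} on $[t_0,t]$ gives $\int_{t_0}^t\cH\,dt'\le C_*e^{C\Lambda}$. Here $C_*$ depends on the state at time $t_0$ but not on $t$, and $C$ depends on neither. We use \eqref{Lest}, Jensen's inequality for the measure $\cB\,dt'$, and the fact that $x\log(e+y/x)$ increases with $x$ and with $y$. This gives
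\[
\Lambda\le Cb\log\big(e+C_*e^{C\Lambda}/b\big)\le C^2b\,\Lambda+Cb\log(e+C_*/b).
\]
Choose $t_0$ so that $C^2b\le1/2$. Then $\Lambda$ stays bounded as $t\to T^*$. By Proposition \ref{dyn}, $\cE$ and $\|\omega\|_{C^\gamma}$ are bounded on $[0,T^*)$, and $\cH\in L^4(0,T^*)$. By \eqref{dtest} the solution has a weak limit at $T^*$. This limit is an $H^s$ state with $\omega\in C^\gamma$, $|f|\le1-\delta$ and $\sg\ge\delta I$. Theorem \ref{main} continues the solution from it.

If $\gamma'<\gamma$, apply this argument to the solution regarded as an $(s,\gamma')$-solution. It shows that $\|(f,u,H)\|_s$ is bounded on $[0,T^*)$. By the Sobolev embedding the hypotheses then hold with $\gamma'=\gamma$, and we are in the first case. \qed

\section{Proof of Lemma \ref{lift}}\label{seclift}

Let $\eta\in C_c^\infty(\R^2)$ be even and nonnegative, with integral one. Let $\chi\in C_c^\infty(-1,1)$ equal $1$ near $0$, with $0\le\chi\le1$ and $|\chi'|\le1+\delta$. Given $\kappa,\ell\in(0,1)$, choose $\zeta\in C_c^\infty(-\ell,\ell)$ with $\zeta(x_3)=x_3$ near $0$ and $-\kappa\le\zeta'\le1$. Define
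\[
\tilde f(x)=\int_{\R^2}\eta(y)f(x'+\kappa x_3y)\,dy,\qquad \psi[f]=\big(-\zeta(x_3)\nabla'\tilde f,\ \chi(x_3)\tilde f\big).
\]

Since $\kappa x_3\nabla'\tilde f=-\int\nabla\eta(y)f(x'+\kappa x_3y)\,dy$, each component of $\psi[f]$ has the form
\[
c(x_3)\int_{\R^2}k(y)f(x'+\kappa x_3y)\,dy,\qquad c,k\in C_c^\infty .
\]
The $W^{k,\infty}$ bounds follow at once, and the Zygmund bounds follow from them by interpolation. This operator multiplies the Fourier coefficient $\hat f(\xi)$ by $c(x_3)\hat k(-\kappa x_3\xi)$. The $j$-th derivative of this factor in $x_3$ has $L^2(-1,1)$ norm at most $C_j(1+|\xi|)^{j-1/2}$. This gives the Sobolev bounds for integer $r$, and interpolation gives the others. So (i) holds.

Now let $f$ be as in (ii), and let $C$ denote constants depending only on $K,\gamma$ and $\eta$. We have
\[
|\tilde f|\le1-\delta,\qquad |\nabla'\tilde f|\le C,\qquad |\partial_3\tilde f|\le C\kappa,\qquad |\nabla\nabla'\tilde f|\le C(\kappa|x_3|)^{\gamma-1}.
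\]
As $|\zeta|\le|x_3|$, it follows that $|\zeta\nabla\nabla'\tilde f|\le C\kappa^{\gamma-1}\min(\ell,|x_3|)^\gamma$. Up to an error of this size,
\[
D\Psi=\begin{pmatrix}I_2&-\zeta'\,\nabla'\tilde f\\ \chi\,(\nabla'\tilde f)^T&1+\chi'\tilde f+\chi\,\partial_3\tilde f\end{pmatrix}.
\]
The determinant of the displayed matrix is
\[
1+\chi'\tilde f+\chi\,\partial_3\tilde f+\chi\zeta'|\nabla'\tilde f|^2\ge1-(1+\delta)(1-\delta)-C\kappa=\delta^2-C\kappa .
\]
Choosing first $\kappa$ and then $\ell$ small, we get $\det D\Psi\ge\delta^2/2$. On $\Gamma$ the error vanishes, and $\partial_3\tilde f=0$ because $\eta$ is even. Hence $\partial_3\Psi=N$ there.

Finally, extend $\Psi$ by the identity for $|x_3|\ge1$ and lift it to $\R^3$. It is a local diffeomorphism at bounded distance from the identity. It is therefore proper, and so a global diffeomorphism. It commutes with the horizontal periods and fixes every point with $|x_3|\ge1$. Thus it induces a diffeomorphism of $\overline\Omega$, which maps $\Omega^\pm$ onto the two sides of the graph of $f$. \qed

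\end{document}
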